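\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}

\title{Penrose Inequalities with Scalar Hair via Spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For gravity coupled to scalar fields with an arbitrary negative potential, we prove that the free energy of a time-symmetric, asymptotically anti-de Sitter, spin initial data set is at least its infimum over spherically symmetric (or planar) data. This holds in all dimensions $n\ge3$, and allows sources and mixed boundary conditions. As a consequence, every black hole with scalar hair that is thermodynamically dominant among symmetric ones gives a sharp Penrose inequality for data without symmetry. For flat conformal infinity, we also find the optimal energy bound at every horizon area in the limit of large volume.
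\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The anti-de Sitter Penrose inequality predicts that an apparent horizon has no more area than the largest static black hole of the same energy \cite{IO,EH}. When scalar fields are present, the dominant energy condition may fail, and the largest black hole may carry scalar hair and have no closed form. In this paper, we prove the Riemannian case of this inequality for spin manifolds in the thermodynamically dominant range, by reducing it to a variational problem in one variable.

Let $n\ge3$ and $m=n-1$. Fix a Riemannian manifold $\mathcal T$, a smooth potential $V:\mathcal T\to(-\infty,0)$, and a point $p_\infty$ with $V(p_\infty)=-nm/2$. We consider manifolds $(M^n,g)$ with a map $\phi:M\to\mathcal T$ such that
\begin{equation}\label{eq:constraint}
R_g\ge|d\phi|^2+2V(\phi).
\end{equation}
This follows from the Hamiltonian constraint on a time-symmetric slice. The conformal infinity $(\Sigma^m,\gamma)$ is either the unit sphere, in which case we set $\kappa=1$, or a closed connected spin manifold with a nonzero parallel spinor, such as a flat torus, in which case $\kappa=0$.

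We first describe the symmetric data. Write $r=e^t$. If $\phi=\phi(t)$ and
\begin{equation}\label{eq:radial}
g=\frac{m^2}{y(t)}\,dt^2+e^{2t}\gamma,
\end{equation}
then the level sets of $t$ have mean curvature $\sqrt y$, and equality in \eqref{eq:constraint} reads
\begin{equation}\label{eq:ode}
y'+\Big(n+\frac{|\phi'|^2}{m}\Big)y=q(\sqrt\kappa\,e^{-t},\phi),
\end{equation}
where $q(k,p)=m^2(m-1)k^2-2mV(p)>0$. A \emph{static end} is a solution $(\bar\phi,\bar y)$ of \eqref{eq:ode} for large $t$ which also solves the static scalar equation
\begin{equation}\label{eq:static}
\nabla_t(\omega\bar y\bar\phi')=m^2\omega\nabla V(\bar\phi),\qquad
\omega=\exp\Big(nt-\frac1m\int_t^\infty|\bar\phi'|^2\Big),
\end{equation}
and satisfies
\begin{equation}\label{eq:limits}
\bar\phi\to p_\infty,\quad\bar\phi'\to0,\quad\bar y\to m^2,\quad e^{-nt}\omega\to1\qquad\text{as }t\to\infty.
\end{equation}
A \emph{boundary condition} is a nonempty set $\mathfrak B$ of static ends together with a function $w:\mathfrak B\to\mathbb R$, which assigns an energy density to each of them. A single end fixes a Dirichlet condition, that is, a source. A family of ends gives the mixed conditions of \cite{HH}, see \eqref{eq:mixed} below.

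A \emph{data set} is a smooth, complete, connected spin manifold $(M^n,g)$ with a smooth map $\phi$ satisfying \eqref{eq:constraint}. Its boundary is compact, possibly empty, and has nonpositive mean curvature with respect to the normal pointing into $M$. Outside a compact set, $M$ is identified with $(r_1,\infty)\times\Sigma$, compatibly with the spin structures. Let $\Sigma_r=\{r\}\times\Sigma$, and let $H$ be its mean curvature toward infinity. We require that each $x\in\Sigma$ is assigned an end $(\bar\phi,\bar y)\in\mathfrak B$, with $w$ bounded and \eqref{eq:limits} uniform in $x$, so that as $r\to\infty$:
\begin{enumerate}
\item $\|r^{-2}g|_{\Sigma_r}-\gamma\|_{C^1(\Sigma)}=o(r^{1-n})$;
\item $\phi-\bar\phi=o(r^{-n/2})$ uniformly, in a chart around $p_\infty$;
\item the mass aspects
\begin{equation}\label{eq:aspect}
\mu_r=w+r^n(H_*-H),\qquad H_*=\sqrt{\bar y}\,\Big(1-\frac1m\langle\bar\phi',\phi-\bar\phi\rangle\Big),
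\end{equation}
are measurable and uniformly bounded.
\end{enumerate}
The energy and the horizon area are
\[
E=\liminf_{r\to\infty}\int_\Sigma\mu_r\,dv_\gamma,\qquad A=\inf_U|\partial U|.
\]
Here $U$ runs over open sets with piecewise smooth boundary and compact complement, and $\partial U$ includes $U\cap\partial M$. Thus $A=|\partial M|$ if $\partial M$ is outer-minimizing. If $\phi$ is constant and $\mathfrak B$ consists of hyperbolic space with $w=0$, then the mean curvature formula of Jang and Miao \cite[Proposition A.1]{JM} shows that $2E$ is the time component of the mass vector of \cite{Wang,CH}.

A \emph{radial black hole} is a data set of the form \eqref{eq:radial}, \eqref{eq:ode} on $[t_0,\infty)\times\Sigma$ with $y(t_0)=0$, whose assigned end is independent of $x$. It is smooth in the variable $\sqrt{t-t_0}$, and its boundary is minimal and outer-minimizing, with radius $r_0=e^{t_0}$. For $\sigma>0$, let $e(\sigma)$ be the infimum of $E/|\Sigma|$ over radial black holes with $r_0^m=\sigma$. The Euler--Lagrange equation of this problem is \eqref{eq:static}. Define
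\[
\mathfrak f(\tau)=\inf_{\sigma>0}\big(e(\sigma)-\tau\sigma\big),\qquad
\hat e(\sigma)=\sup_{\tau\ge0}\big(\mathfrak f(\tau)+\tau\sigma\big).
\]
Extending a profile $\phi(t)$ inward increases $y$, so $e$ is nondecreasing. Hence $\hat e$ is the convex envelope of $e$ on $(0,\infty)$. Physically, $(E-\tau A)/8\pi$ is the free energy at temperature $\tau/2\pi$.

\begin{theorem}\label{thm:main}
Let $n\ge3$. For any potential $V<0$ and any boundary condition, every data set satisfies
\begin{equation}\label{eq:main}
E-\tau A\ge|\Sigma|\,\mathfrak f(\tau)\qquad\text{for all }\tau\ge0.
\end{equation}
Equivalently, $E\ge|\Sigma|\,\hat e(A/|\Sigma|)$.
\end{theorem}

The horizon may be disconnected, and $V$ need not come from a superpotential. Since radial black holes are data sets, the right side of \eqref{eq:main} is optimal for each $\tau$. The sharp Penrose inequality follows by subtraction.

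\begin{corollary}\label{cor:penrose}
Suppose that a static radial black hole, with energy $E_0$ and area $A_0$, minimizes $E-\tau A$ among radial black holes for some $\tau>0$. Then every data set satisfies $E-E_0\ge\tau(A-A_0)$. In particular, $E\le E_0$ implies $A\le A_0$.
\end{corollary}

For a concrete case, take $\Sigma=\mathbb S^2$, $\mathcal T=\mathbb R$ and $V=-3-\phi^2+O(\phi^4)$. Static ends have expansions
\[
\phi=\frac{\phi_1}{r}+\frac{\phi_2}{r^2}+\cdots,\qquad
\frac y4=1+\frac{2+\phi_1^2}{2r^2}-\frac{\mu_0}{r^3}+\cdots.
\]
Given a smooth function $\mathcal W$ with $\mathcal W(0)=\mathcal W'(0)=0$, let $\mathfrak B$ consist of the ends with $\phi_2=\mathcal W'(\phi_1)$, and set
\begin{equation}\label{eq:mixed}
w=\mu_0+\phi_1\phi_2+\mathcal W(\phi_1).
\end{equation}
Then $E$ is the usual conserved energy for this mixed condition. Hao and Yu \cite{HY} studied this setting in spherical symmetry and left the nonsymmetric case open. For negative potentials, we can remove the symmetry from the time-symmetric case of their first theorem.

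\begin{corollary}\label{cor:HY}
In this setting, suppose that $V<0$ and that all spherically symmetric, time-symmetric, untrapped solutions of the constraints on $\mathbb R^3$ have nonnegative energy. Then every data set with $A=4\pi\varrho^2$ satisfies
\[
\frac{E}{4\pi}\ge
\begin{cases}2\varrho^2&\text{if }\varrho\le1,\\ \varrho+\varrho^3&\text{if }\varrho\ge1.\end{cases}
\]
\end{corollary}

\begin{proof}
By \cite[Theorem 1]{HY}, this bound holds for radial black holes with $\phi_2=\mathcal W'(\phi_1)$. These suffice to compute $e$, by Remark \ref{rmk:tails}. The bound is convex and nondecreasing in $\varrho^2$, so it holds for $\hat e$ as well.
\end{proof}

When $\kappa=0$, the function $e$ does not depend on $\gamma$. The next theorem shows that its convex envelope is the exact answer at every area when $\Sigma$ is large.

\begin{theorem}\label{thm:maxwell}
Let $\kappa=0$ and let $\mathfrak B$ consist of one end. Let $\sigma>0$ and $e_1>\hat e(\sigma)$. For every large $L$, there is a data set with conformal infinity $\Sigma^L=(\Sigma,L^2\gamma)$, with minimal and outer-minimizing boundary, such that
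\[
A=\sigma|\Sigma^L|,\qquad E<e_1|\Sigma^L|.
\]
In particular, if $e$ is not convex, then $\hat e$ cannot be replaced by $e$ in Theorem \ref{thm:main}.
\end{theorem}

We add some comments on related work and on the scope of these results.

\begin{remark}
The asymptotically flat Riemannian Penrose inequality is due to Huisken--Ilmanen \cite{HI} and Bray \cite{Bray}. With a negative cosmological constant, Lee and Neves \cite{LN} treated nonpositive mass, and the recent preprints \cite{OAI1,OAI2} give the inequality for $n=3$ and $\Sigma=\mathbb S^2$ under the dominant energy condition. That condition amounts here to $V\ge V(p_\infty)$, and the extremals are then vacuum solutions. For general potentials, the earlier results known to us assume symmetry. Folkestad \cite{Folk} found radial data violating the vacuum bound, Engelhardt and Nally \cite{EN} showed that a weak superpotential excludes such data, and Hao and Yu \cite{HY} found the sharp radial bound for $V=-3-\phi^2$.

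For the last potential and a fixed source $\phi_1\ne0$, it follows from \cite[(15) and Section S2]{HY} that $e$ is continuous, grows faster than linearly, and is attained by static black holes with nonconstant $\phi$. Corollary \ref{cor:penrose} therefore applies, with a hairy extremal, for every large $\tau$.
\end{remark}

\begin{remark}
Nonconvexity of $e$ corresponds to a first-order phase transition, where inhomogeneous black branes have been found numerically \cite{JJS,Bea}. Theorems \ref{thm:main} and \ref{thm:maxwell} justify the Maxwell construction: in large volume, no data set does better than a mixture of two homogeneous phases.
\end{remark}

\begin{remark}
The proof builds on Witten's argument \cite{Witten} as extended by Boucher \cite{Boucher} and Townsend \cite{Townsend}, where a superpotential $P(\phi)$ is the mass term of the Dirac operator. We let the mass term depend on the spinor too, so the Dirac equation becomes nonlinear. Positivity then reduces to a Hamilton--Jacobi inequality, which we solve by a minimax over radial data. The Hamilton--Jacobi reading of superpotentials is familiar from \cite{dBVV}.
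\end{remark}

\begin{remark}
For $\kappa=1$, we do not obtain the sharp bound at areas where $\hat e<e$. This range contains the small black holes below the Hawking--Page transition, including the hairy ones of \cite[Theorem 2]{HY}. We also do not classify the cases of equality or treat trapped surfaces in general slices.
\end{remark}

Section \ref{sec:prelim} contains the spinor identity, the existence result for the Dirac equation, and a gluing lemma for radial data. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Theorem \ref{thm:maxwell} is not needed for it and is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $\langle\cdot,\cdot\rangle$ for the real inner product on spinors and $D=\sum e_i\cdot\nabla_i$ for the Dirac operator. Clifford multiplication is skew, with $e_i\cdot e_i\cdot=-1$. For a pair of spinor fields $\psi=(\xi,\eta)$, set
\[
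a=|\xi|,\quad b=|\eta|,\quad N=a^2+b^2,\quad S=a^2-b^2,
\]
and define vector fields $Y$ and $Z$ by
\[
Y_i=\langle e_i\cdot\xi,\eta\rangle,\qquad
Z_i=\langle\nabla_i\xi+e_i\cdot D\xi,\xi\rangle+\langle\nabla_i\eta+e_i\cdot D\eta,\eta\rangle.
\]
Note that $2|Y|\le2ab=\sqrt{N^2-S^2}$.

\subsection{A nonlinear Dirac equation}

Let $f(a,b,p)$ be a smooth function which is constant for $(a,b)$ outside a compact subset of $(0,\infty)^2$. We evaluate it at $p=\phi(x)$ and consider the system
\begin{equation}\label{eq:dirac}
2mD\xi=nf\eta+\frac{f_a}{a}\,Y\cdot\xi,\qquad
2mD\eta=-nf\xi+\frac{f_b}{b}\,Y\cdot\eta.
\end{equation}
For $0\le\theta\le ab$, define
\begin{align*}
\mathcal H_\theta[f]&=\Big(\frac nmf^2+2V\Big)N\\
&\qquad+\theta^2\Big(\frac{2f}{m}\Big(\frac{f_a}{a}+\frac{f_b}{b}\Big)-\frac{m-1}{m}(f_a^2+f_b^2)-\frac{4|\nabla_pf|^2}{N}\Big),\\
\Xi[f]&=\frac1m\big(2f-(m-1)(af_a+bf_b)\big).
\end{align*}

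\begin{proposition}\label{prop:witten}
Suppose that, for some function $\rho=\rho(N)\ge0$,
\begin{equation}\label{eq:super}
\mathcal H_\theta[f]\ge2\rho\,ab\,|\Xi[f]|+\rho^2N\qquad\text{for }\theta=0\text{ and }\theta=ab.
\end{equation}
If \eqref{eq:constraint} holds, then every smooth solution of \eqref{eq:dirac} satisfies
\begin{equation}\label{eq:div}
2\dv(Z+fY)\ge\max\Big\{\frac12\mathcal H_{|Y|}[f],\ \rho(N)|\nabla N|\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let
\[
B_i=-fe_i\cdot\eta+\frac{f_a}{a}Y_i\xi,\qquad \tilde B_i=fe_i\cdot\xi+\frac{f_b}{b}Y_i\eta.
\]
The Lichnerowicz formula and the chain rule give
\begin{align*}
\dv(Z+fY)&=|\nabla\xi|^2-|D\xi|^2+\langle\nabla\xi,B\rangle
+|\nabla\eta|^2-|D\eta|^2+\langle\nabla\eta,\tilde B\rangle\\
&\qquad+\tfrac14R_gN+\langle\nabla_pf,d\phi(Y)\rangle.
\end{align*}
The first equation of \eqref{eq:dirac} says that $\sum e_i\cdot B_i=2mD\xi$. Setting $T_i=-\frac12B_i-e_i\cdot D\xi$ and expanding the square, we get
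\[
|\nabla\xi|^2-|D\xi|^2+\langle\nabla\xi,B\rangle=|\nabla\xi-T|^2+m|D\xi|^2-\tfrac14|B|^2.
\]
Since $\langle Y\cdot\xi,\eta\rangle=|Y|^2$,
\begin{align*}
|B|^2&=nf^2b^2+\Big(\frac{2ff_a}{a}+f_a^2\Big)|Y|^2,\\
4m^2|D\xi|^2&=n^2f^2b^2+\Big(\frac{2nff_a}{a}+f_a^2\Big)|Y|^2,\\
\langle T_i,\xi\rangle&=\frac{1}{2m}\big(f-(m-1)af_a\big)Y_i.
\end{align*}
The same formulas hold for $\eta$, $\tilde B$ and $\tilde T_i=-\frac12\tilde B_i-e_i\cdot D\eta$, with $a$ and $b$ exchanged. By \eqref{eq:constraint},
\[
\tfrac14R_gN+\langle\nabla_pf,d\phi(Y)\rangle\ge\tfrac12VN-N^{-1}|\nabla_pf|^2|Y|^2.
\]
With $Q=(\nabla\xi-T,\nabla\eta-\tilde T)$, we conclude that
\[
2\dv(Z+fY)\ge2|Q|^2+\tfrac12\mathcal H_{|Y|}[f],\qquad
\nabla_iN=\Xi[f]\,Y_i+2\langle Q_i,\psi\rangle.
\]
The second formula gives $\rho|\nabla N|\le\rho\,ab\,|\Xi[f]|+\frac12\rho^2N+2|Q|^2$. As $\mathcal H_\theta$ is affine in $\theta^2$, the inequality \eqref{eq:super} holds at $\theta=|Y|$, and \eqref{eq:div} follows.
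\end{proof}

If $f=F(N,S,p)/(2ab)$, we use $F_a=2a(F_N+F_S)=2b(f+af_a)$ and $F_b=2b(F_N-F_S)=2a(f+bf_b)$ to find
\begin{equation}\label{eq:HJ}
\begin{aligned}
\tfrac12\mathcal H_{ab}[f]=FF_N&-\frac{m-1}{2m}\big(NF_N^2+2SF_NF_S+NF_S^2\big)\\
&+NV-\frac{|\nabla_pF|^2}{2N}.
\end{aligned}
\end{equation}

Now let $\Omega\subset M$ be a compact domain with outward normal $\nu$ and boundary mean curvature $H$. On $\partial\Omega$, put $\psi_\pm=(\xi\mp\nu\cdot\eta)/\sqrt2$, so that
\[
N=|\psi_+|^2+|\psi_-|^2,\quad S=2\langle\psi_+,\psi_-\rangle,\quad 2\langle Y,\nu\rangle=|\psi_+|^2-|\psi_-|^2.
\]
The boundary Dirac operator $D^\partial=\nabla_\nu+\nu\cdot D+H/2$ is symmetric and anticommutes with $\nu\cdot$. Therefore
\begin{equation}\label{eq:flux}
2\int_{\partial\Omega}\langle Z+fY,\nu\rangle
=\int_{\partial\Omega}\Big(4\langle D^\partial\psi_+,\psi_-\rangle-HN+2f\langle Y,\nu\rangle\Big).
\end{equation}

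\begin{lemma}\label{lem:exist}
Let $h$ be the constant value of $f$ outside a compact set. Suppose that $h>|H|$ on $\partial\Omega$ and $nh^2+2mV(\phi)>0$ on $\Omega$. Then \eqref{eq:dirac} has a smooth solution on $\Omega$ with any prescribed smooth value of $\psi_+$.
\end{lemma}

\begin{proof}
Let $\mathcal D\psi=(D\xi-\frac{nh}{2m}\eta,\,-D\eta-\frac{nh}{2m}\xi)$. The condition $\psi_+=0$ says that $\psi$ is fixed by the involution $(\xi,\eta)\mapsto(\nu\cdot\eta,-\nu\cdot\xi)$. This involution anticommutes with the symbol of $\mathcal D$ in the normal direction and commutes with it in tangential directions. It is thus a chirality condition, under which $\mathcal D$ is elliptic and self-adjoint, see \cite{BB,CZ}.

Apply \eqref{eq:div} and \eqref{eq:flux}, with $f\equiv h$ and $\rho=0$, to an element of the kernel. We get
\[
\frac12\int_\Omega\Big(\frac nmh^2+2V\Big)N\le-\int_{\partial\Omega}(H+h)N,
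\]
so $\psi=0$. Hence the linear boundary value problem is uniquely solvable in $H^1$ for right sides in $L^2$.

The system \eqref{eq:dirac} has the form $\mathcal D\psi=\mathcal N(x,\psi)$, where $\mathcal N$ is smooth and compactly supported in $\psi$. Solving the linear problem with right side $\mathcal N(x,\psi)$ defines a continuous map of $L^2$ whose image is bounded in $H^1$. By Schauder's theorem it has a fixed point. Since $\mathcal N$ is bounded, the fixed point lies in $W^{1,s}$ for all finite $s$, and it is smooth by elliptic regularity.
\end{proof}

\subsection{Attaching a static end}

The term involving $\phi-\bar\phi$ in \eqref{eq:aspect} accounts for the cost of returning to the reference profile.

\begin{lemma}\label{lem:glue}
Let $(\bar\phi,\bar y)\in\mathfrak B$ and $r=e^t$. Let $\varphi:[t_0,t]\to\mathcal T$ be piecewise smooth with $d:=\varphi(t)-\bar\phi(t)=o(r^{-n/2})$, and let $y$ solve \eqref{eq:ode} for $\varphi$ with $y(t_0)=0$. Then $\varphi$ has a piecewise smooth extension, equal to $\bar\phi$ on $[t+1,\infty)$, whose energy density $\mathbf e$ satisfies
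\[
(1+o(1))(\mathbf e-w)=\frac{r^n}{2m}\big(H_*^2-y(t)\big)+o(1)\qquad\text{as }r\to\infty.
\]
Here $H_*$ is given by \eqref{eq:aspect} with $\phi=\varphi(t)$. The errors depend only on $r^{n/2}|d|$ and on the rates in \eqref{eq:limits}.
\end{lemma}

\begin{proof}
Extend $\varphi$ by $\varphi(t+s)=\bar\phi(t+s)+(1-s)d$ for $0\le s\le1$, and by $\bar\phi$ afterwards. Let $z=\omega(y-\bar y)$ and $\epsilon=(|\varphi'|^2-|\bar\phi'|^2)/m=O(|d|)$. By \eqref{eq:ode},
\[
z'+\epsilon z=-\omega\big(\epsilon\bar y+2mV(\varphi)-2mV(\bar\phi)\big).
\]
The right side is $O(r^n|d|)$ on $[t,t+1]$. By \eqref{eq:static}, it equals
\[
-\tfrac2m\big(\omega\bar y\langle\bar\phi',\varphi-\bar\phi\rangle\big)'+O(r^n|d|^2).
\]
We integrate with the factor $\exp\int\epsilon=1+O(|d|)$ and obtain
\begin{align*}
(1+o(1))\,z(t+1)&=\omega\Big(y-\bar y+\frac2m\bar y\langle\bar\phi',d\rangle\Big)(t)+o(1)\\
&=\omega(t)\big(y(t)-H_*^2\big)+o(1).
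\end{align*}
On $[t+1,\infty)$ the function $z$ is constant, so $\mathbf e=w-z(t+1)/(2m)$.
\end{proof}

\begin{remark}\label{rmk:tails}
Rounding the corners of $\varphi$ changes $\mathbf e$ arbitrarily little, so $\mathbf e\ge e(r_0^m)$. Applying the lemma to a radial black hole gives $\mathbf e=\mu_r+o(1)$. Thus $e$ can be computed from profiles which agree with an element of $\mathfrak B$ for large $t$.
\end{remark}

\subsection{Example cases}

If $\mathcal T$ is a point, $\bar y=m^2(1+\kappa r^{-2})$ and $w=0$, then the radial black holes are the Kottler metrics, and
\[
e(r_0^m)=\frac m2\big(r_0^n+\kappa r_0^{n-2}\big).
\]
Here $\hat e=e$ if $\kappa=0$ or $r_0\ge1$, and $\hat e(\sigma)=m\sigma$ otherwise.

Next let $\kappa=0$ and $-2mV=nP^2-m|\nabla P|^2$, with $P>0$ and $P(p_\infty)=m$. Let $\mathfrak B$ consist of a domain wall $\bar\phi'=-m\nabla P/P$, $\bar y=P^2$, with $w=0$. For any profile, put $u=(r_0/r)^n$ and $z=y-(1-u)P^2$. Then $z(t_0)=0$ and
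\[
z'+\Big(n+\frac{|\phi'|^2}{m}\Big)z=-mu|\nabla P|^2-m(1-u)\Big|\nabla P+\frac Pm\phi'\Big|^2\le0.
\]
By Remark \ref{rmk:tails}, $e(\sigma)\ge\frac m2\sigma^{n/m}$; compare \cite{EN}. Hence $\mathfrak f(\tau)$ is finite for all $\tau$ in these models, whether or not $e$ is convex.

\section{Penrose inequalities via spinors}\label{sec:proof}

Let $\mathcal O\subset\mathcal T$ be a relatively compact open set containing the closure of $\phi(M)$, and let $P_0=(-2mV/n)^{1/2}$. We first construct a function $f$ satisfying \eqref{eq:super}, and then estimate the boundary terms.

Fix $\tau>0$ and $0<\delta<\frac14$. Given $k\in\mathbb R$ and a piecewise smooth path $\varphi:[-\ell,0]\to\mathcal O$ with $\ell\ge0$, solve
\[
y'+\Big(n+\frac{|\varphi'|^2}{m}\Big)y=q(ke^{-t},\varphi),\qquad y(-\ell)=0,
\]
and set $H(\varphi,k)=\sqrt{y(0)}$. For $k=\sqrt\kappa/r$, this is the mean curvature at radius $r$ of radial data with $r_0=re^{-\ell}$. By linearity,
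\begin{equation}\label{eq:linear}
H(\varphi,k)^2=\alpha k^2+\beta,\qquad0\le\alpha\le m^2,\quad0\le\beta\le\sup_{\mathcal O}P_0^2,
\end{equation}
where $\alpha$ and $\beta$ depend only on $\varphi$. For $N>0$, $S\in\mathbb R$ and $p\in\mathcal O$, define
\begin{align*}
\Phi(N,k,p)&=\sup_{\varphi(0)=p}\big(NH(\varphi,k)+\tau e^{-m\ell}\big),\\
F(N,S,p)&=\min_{k\in\mathbb R}\big(\Phi(N,k,p)-mkS+\delta|k|^m\big).
\end{align*}
The minimum exists because $m\ge2$, and the minimizers are locally bounded. Constant paths with $\ell=0$ and with $\ell\to\infty$ show that
\[
\Phi\ge\max\Big\{\tau,\ N\sqrt{m^2k^2+P_0^2}\Big\}.
\]
Together with \eqref{eq:linear}, this gives the following for $|S|\le N$, uniformly in $S$ and $p$:
\begin{equation}\label{eq:Fbounds}
F\ge P_0\sqrt{N^2-S^2},\qquad F(N,0,p)\ge\tau,\qquad\lim_{N\to0}F=\tau.
\end{equation}
It also shows that $F$ has a positive lower bound when $|S|\le N$ and $N$ is bounded.

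\begin{lemma}\label{lem:HJ}
The function $F$ is locally Lipschitz, and the right side of \eqref{eq:HJ} is nonnegative wherever $F$ is differentiable.
\end{lemma}

\begin{proof}
Continue a path ending at $p$ by a geodesic $p(t)$, $0\le t\le s$, with $p'(0)=\zeta$. For any $\lambda\ge0$, the function $H=\sqrt y$ satisfies
\[
H'=\frac{q}{2H}-\Big(n+\frac{|\zeta|^2}{m}\Big)\frac H2\ge\lambda\sqrt q-\Lambda H,\qquad
\Lambda=\frac12\Big(\lambda^2+n+\frac{|\zeta|^2}{m}\Big).
\]
Put $J(k,s)=\int_0^sq(ke^{-t},p(t))^{1/2}\,dt$. Then $e^{\Lambda s}H(s)\ge H(0)+\lambda J(k,s)$. Taking the supremum over the original paths,
\begin{equation}\label{eq:dpp}
\Phi\big(Ne^{(\Lambda-m)s},ke^{-s},p(s)\big)\ge e^{-ms}\big(\Phi(N,k,p)+\lambda NJ(k,s)\big).
\end{equation}
By \eqref{eq:linear}, $\Phi$ is locally Lipschitz in $(N,k)$. Taking $\lambda=0$ and $|\zeta|=1$ in \eqref{eq:dpp}, we see that it is locally Lipschitz in $p$. So is $F$.

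Suppose that $F$ is differentiable at $(N,S,p)$. Any minimizer $k_0$ there satisfies $F_S=-mk_0$, so it is unique. Let $k_se^{-s}$ be a minimizer for the left side of
\[
F\big(Ne^{(\Lambda-m)s},Se^{(1-m)s},p(s)\big)\ge e^{-ms}\big(F(N,S,p)+\lambda NJ(k_s,s)\big).
\]
This inequality follows from \eqref{eq:dpp}, because $kS$ and $|k|^m$ are both multiplied by $e^{-ms}$. By uniqueness, $k_s\to k_0$ as $s\to0$. Differentiating at $s=0$, we obtain
\[
(\Lambda-m)NF_N-(m-1)SF_S+\langle\nabla_pF,\zeta\rangle+mF\ge\lambda N\sqrt{q_0},
\]
where $q_0=q(k_0,p)=(m-1)F_S^2-2mV>0$. Letting $\lambda\to\infty$ shows that $F_N>0$. Now choose
\[
\lambda=\frac{\sqrt{q_0}}{F_N},\qquad\zeta=-\frac{m\nabla_pF}{NF_N},
\]
and multiply by $F_N/m$. This gives the assertion.
\end{proof}

The function $F/(2ab)$ is singular where the spinor vanishes. We remove the singularity in a way that produces the horizon area.

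\begin{proposition}\label{prop:f}
Let $K\subset\mathcal O$ be compact, $N_2\ge1$ and $\epsilon_0>0$. There are a nonnegative $\rho\in C_c^\infty((0,1))$ with $\int\rho\ge(1-3\delta)\tau$, and a smooth $f>0$ defined for $a,b\ge0$ and $p$ near $K$, such that:
\begin{enumerate}
\item[(i)] $f$ equals a constant, which can be taken arbitrarily large, for $(a,b)$ outside a compact subset of $(0,\infty)^2$;
\item[(ii)] $f$ satisfies \eqref{eq:super};
\item[(iii)] $Nf\ge\int_0^N\rho$ when $a=b$;
\item[(iv)] $2abf\le F+\epsilon_0$ when $0<N\le N_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v=\sup_{\mathcal O}|V|$. By \eqref{eq:Fbounds}, we can choose $N_1\in(0,1)$ with $2N_1v<\delta^2\tau^2$ such that $(1-\delta)\tau<F<2\tau$ for $|S|\le N\le N_1$. Let
\[
G(N)=\tau(N/N_0)^\delta,
\]
where $N_0<N_1$ is so small that $G(N_1)>2\tau$. For $N\le N_1$ we have $G^2\ge\tau^2N$, and hence
\begin{equation}\label{eq:G}
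2N^2v\le\delta^2G^2.
\end{equation}
Choose $\rho$ with compact support in $\{0<G<(1-\delta)\tau\}$, such that $0\le\rho\le(1-2\delta)G'$ and $\int\rho\ge(1-3\delta)\tau$. Define
\[
f_1=\frac{F}{2ab},\qquad f_2=\frac{G}{2ab},\qquad f_3=\Big(\frac{N}{N_2}\Big)^{1/m}\inf_{\mathcal O}P_0,
\]
with the convention that $f_2=+\infty$ for $N>N_1$. For a large constant $h$, let
\[
f_0=\min\big\{h,\max\{f_3,\min\{f_1,f_2\}\}\big\}.
\]
Since $f_1<f_2$ near $N=N_1$, the function $f_0$ is locally Lipschitz. The maximum in its definition tends to infinity as $(a,b)$ leaves compact subsets of $(0,\infty)^2$, so $f_0$ satisfies (i). By \eqref{eq:Fbounds} and \eqref{eq:G}, we have $f_1,f_2\ge P_0$, and so $f_0\ge P_0$. It follows that $f_0\le f_1$ for $N\le N_2$. When $a=b$, we have $Nf_1\ge\tau$ and $Nf_2=G$, so $f_0$ satisfies (iii) if $h\ge\max\rho$.

We claim that $f_0$ satisfies \eqref{eq:super} almost everywhere. It is enough to check each of the four functions on the set where it equals $f_0$.

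\smallskip
$\bullet$ Where $f_0=f_1$: here $\rho=0$, since $f_0\le f_2<f_1$ on the support of $\rho$. The case $\theta=0$ follows from $f_1\ge P_0$, and the case $\theta=ab$ is Lemma \ref{lem:HJ}.

\smallskip
$\bullet$ Where $f_0=f_2$: by \eqref{eq:HJ}, \eqref{eq:G} and $f_2\ge G/N$,
\[
\tfrac12\mathcal H_{ab}[f_2]\ge(\delta-\delta^2)\frac{G^2}{N},\qquad
\tfrac12\mathcal H_0[f_2]\ge\frac{1-\delta^2}{2}\,\frac{G^2}{N}.
\]
Since $f_2$ is homogeneous of degree $2\delta-2$ in $(a,b)$, we have $0<\Xi[f_2]\le2f_2$. Thus half of the right side of \eqref{eq:super} is at most
\[
\rho G+\tfrac12\rho^2N\le\big(\delta-\tfrac32\delta^2\big)\frac{G^2}{N}.
\]

\smallskip
$\bullet$ Where $f_0=f_3$: here $f_3\ge P_0$, so $N\ge N_2$, $\rho=0$ and $\mathcal H_0\ge0$. The coefficient of $\theta^2$ in $\mathcal H_\theta[f_3]$ is $4(m+1)f_3^2/(m^3N)>0$.

\smallskip
$\bullet$ Where $f_0=h$: the left side of \eqref{eq:super} is $(nh^2/m+2V)N$ and the right side is at most $(2\rho h/m+\rho^2)N$. The inequality holds for large $h$.

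\smallskip
This proves the claim. For $\epsilon>0$, the function $(1+\epsilon)f_0$ satisfies \eqref{eq:super} almost everywhere with a margin of at least $4\epsilon|V|N$. The difference of the two sides of \eqref{eq:super} is continuous in $(a,b,p,f,df)$ and concave in $df$, so we can smooth as in \cite{FS}. Namely, mollify in finitely many charts covering $K$, and patch with a partition of unity in $p$. The differential of the result is an average of nearby differentials of $(1+\epsilon)f_0$, up to a uniformly small error. By Jensen's inequality, (ii) holds on the compact set where the function has changed, once the mollification is fine enough. Property (i) is preserved, and we can arrange that $f_0\le f\le f_0+2\epsilon h$. This gives (iii), and (iv) if $2\epsilon hN_2\le\epsilon_0$.
\end{proof}

We are ready to prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau\ge0$. We may assume that $\mathfrak f=\mathfrak f(\tau)$ is finite. Fix $0<\delta<\frac14$. For large $r$, set
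\[
k=\frac{\sqrt\kappa}{r},\qquad\tau_r=(1-\delta)\tau+\delta r^{-m}>0.
\]
Define $\Phi$ and $F$ with $\tau_r$ in place of $\tau$. Take $f$ and $\rho$ from Proposition \ref{prop:f}, with $K=\overline{\phi(M)}$, $N_2=2r$ and $\epsilon_0=\delta r^{-m}$. All error terms below are uniform on $\Sigma_r$ as $r\to\infty$, with $\delta$ fixed.

We begin by bounding $\Phi$ at a point of $\Sigma_r$. Let $\varphi$ be any path ending at the value of $\phi$ there, and let $r_0=re^{-\ell}$. Attach the end assigned to this point, using Lemma \ref{lem:glue}. The resulting energy density is at least $\mathfrak f+\tau r_0^m$. Since $H_*\to m$ and $H(\varphi,k)^2-H_*^2\ge2H_*(H(\varphi,k)-H_*)$, we get
\[
r^n\big(H(\varphi,k)-H_*\big)\le w-\mathfrak f-(1-\delta)\tau r_0^m+o(1).
\]
By \eqref{eq:aspect}, this implies
\begin{equation}\label{eq:sharp}
\Phi(r,k,\phi)-rH\le r^{-m}\big(\mu_r-\mathfrak f+\delta+o(1)\big).
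\end{equation}
It also implies $\beta\le m^2+o(1)$ in \eqref{eq:linear}. Hence, for $N\ge r$ and each fixed $j\in\mathbb R$,
\begin{equation}\label{eq:crude}
F(N,S,\phi)\le mN\sqrt{1+j^2}-mjS+o(1)N.
\end{equation}

Next we choose the boundary data. On $(\Sigma,\gamma)$ there is a Killing or parallel spinor of constant length with Dirac eigenvalue $m\sqrt\kappa/2$. The operator $D^\partial$ is the Dirac operator of $\Sigma_r$, or two copies of it with opposite signs. Transfer this spinor to $\Sigma_r$ by the isometry of spinor bundles in \cite{BG}. By condition (1), we obtain $\chi$ with
\[
|\chi|^2=r,\qquad\Big|D^\partial\chi-\frac{mk}{2}\chi\Big|=o(r^{-n})|\chi|.
\]
Let $\Omega$ be the compact region bounded by $\Sigma_r$ and $\partial M$. Take the constant in Proposition \ref{prop:f}(i) large enough for Lemma \ref{lem:exist}, and solve \eqref{eq:dirac} on $\Omega$ with $\psi_+=\chi$ on $\Sigma_r$ and $\psi_+=0$ on $\partial M$.

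On $\partial M$, we have $a=b$ and $2\langle Y,\nu\rangle=-N$, and the mean curvature with respect to the outward normal of $\Omega$ is nonnegative. Therefore \eqref{eq:div}, \eqref{eq:flux} and Proposition \ref{prop:f}(iii) give
\begin{equation}\label{eq:balance}
\int_\Omega\rho(N)|\nabla N|+\int_{\partial M}\int_0^N\rho\le\int_{\Sigma_r}I,
\end{equation}
where
\[
I=mkS-HN+2f\langle Y,\nu\rangle+o(r^{-n})N.
\]
By the coarea formula, the left side of \eqref{eq:balance} equals
\[
\int_0^1\rho(c)\big(|\{N=c\}|+|\partial M\cap\{N>c\}|\big)\,dc.
\]
Since $N\ge r>1$ on $\Sigma_r$, the set $\{N>c\}\cup(M\setminus\Omega)$ is a competitor in the definition of $A$ for almost every $c\in(0,1)$. Thus
\begin{equation}\label{eq:area}
(1-3\delta)\tau_rA\le\int_{\Sigma_r}I.
\end{equation}

It remains to bound $I$. Write $|\psi_-|^2=\vartheta r$ on $\Sigma_r$, so that $N=(1+\vartheta)r$ and $2\langle Y,\nu\rangle=(1-\vartheta)r\le2ab$. Note that $H\to m$.

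\smallskip
$\bullet$ Where $\vartheta\le\delta$: Proposition \ref{prop:f}(iv) and the definition of $F$ give
\[
2f\langle Y,\nu\rangle+mkS\le\Phi(N,k,\phi)+2\delta r^{-m}.
\]
Also $\Phi(N,k,\phi)\le(1+\vartheta)\Phi(r,k,\phi)$. By \eqref{eq:sharp} and the boundedness of $\mu_r$,
\begin{equation}\label{eq:I}
I\le r^{-m}\big(\mu_r-\mathfrak f+C\delta+o(1)\big),
\end{equation}
where $C$ is independent of $r$ and $\delta$.

\smallskip
$\bullet$ Where $\delta<\vartheta<1$: by Proposition \ref{prop:f}(iv),
\[
2f\langle Y,\nu\rangle\le(F+\epsilon_0)\frac{(1-\vartheta)r}{\sqrt{N^2-S^2}},
\]
and the last fraction is at most $1$. If $|S|\ge\sqrt\delta N$, we use \eqref{eq:crude} with $j=\pm\sqrt{\delta/(1-\delta)}$ of the same sign as $S$. If $|S|<\sqrt\delta N$, the fraction is at most $\sqrt{1-\delta}$, and we use $j=0$. In both cases,
\[
2f\langle Y,\nu\rangle\le\big(m\sqrt{1-\delta}+o(1)\big)N.
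\]
Hence $I\le\big(m\sqrt{1-\delta}-m+o(1)\big)N$, which implies \eqref{eq:I} for large $r$.

\smallskip
$\bullet$ Where $\vartheta\ge1$: here $f\langle Y,\nu\rangle\le0$, so $I\le(-m+o(1))N$, and \eqref{eq:I} holds again.

\smallskip
The area element of $\Sigma_r$ is $(1+o(1))r^m\,dv_\gamma$. Inserting \eqref{eq:I} into \eqref{eq:area} and taking the lower limit as $r\to\infty$, we arrive at
\[
(1-3\delta)(1-\delta)\tau A\le E-|\Sigma|\,\mathfrak f+C\delta|\Sigma|.
\]
Letting $\delta\to0$ proves \eqref{eq:main}.
\end{proof}

\appendix
\section{Data sets with two phases}

Here we place two radial black holes side by side. The cost of the transition between them is small once $\Sigma$ is scaled up.

\begin{proof}[Proof of Theorem \ref{thm:maxwell}]
If $e(\sigma)<e_1$, a radial black hole suffices. Otherwise, there are radial black holes with area densities $\sigma_0<\sigma<\sigma_1$ and energy densities $\mathbf e_0,\mathbf e_1$, and a number $\theta\in(0,1)$, such that
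\[
(1-\theta)\sigma_0+\theta\sigma_1=\sigma,\qquad(1-\theta)\mathbf e_0+\theta\mathbf e_1<e_1.
\]
By Remark \ref{rmk:tails}, we may assume that both profiles equal $\bar\phi$ for large $t$. Each can be retracted into this common tail by reparametrization. They are therefore joined by a smooth family of profiles $\phi_\lambda$ on $[t_\lambda,\infty)$, $0\le\lambda\le1$, all equal to $\bar\phi$ for large $t$. Let $\mathbf e_\lambda$ be their energy densities. Choose a smooth function $\lambda:\Sigma\to[0,1]$, equal to $0$ or $1$ outside a set of small measure, so that $e^{mt_\lambda}$ has mean $\sigma$ and $\mathbf e_\lambda$ has mean less than $e_1$.

For each $x\in\Sigma$, let $y(\cdot,x)$ solve \eqref{eq:ode} for $\phi_{\lambda(x)}$, with $y(t_{\lambda(x)},x)=0$ and with $\epsilon e^{-(n+1)t}$ subtracted from the right side. For small $\epsilon>0$, the right side stays positive and the energy densities change by $O(\epsilon)$. Fix $\epsilon$ so that their mean is still less than $e_1$.

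Choose a smooth function $t(s,x)$ on $[0,\infty)\times\Sigma$, with $\partial_st>0$ for $s>0$, which equals $t_{\lambda(x)}+s^2$ for small $s$ and equals $s$ for large $s$. Since $y$ has a simple zero at $t_\lambda$, the function $u=m\,\partial_st/\sqrt y$ is smooth and positive. Set
\[
g=u^2ds^2+L^2e^{2t}\gamma,\qquad\phi=\phi_{\lambda(x)}(t).
\]
The level sets of $s$ are umbilic, with mean curvature $\sqrt y$. Let $R_s$, $\Delta_s$ and $d_s$ denote their scalar curvature, Laplacian and tangential differential. The Gauss and Riccati equations give
\[
R_g-|d\phi|^2-2V(\phi)=\frac\epsilon m e^{-(n+1)t}+R_s-\frac{2\Delta_su}{u}-|d_s\phi|^2.
\]
The sum of the last three terms is $L^{-2}$ times a smooth function independent of $L$. For large $s$, both $t$ and $\phi$ are independent of $x$, the metric $\gamma$ is scalar-flat, and the derivatives of $u$ in $x$ are $O(e^{-ns})$. So this function is $O(e^{-(n+2)s})$, and \eqref{eq:constraint} holds for large $L$.

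The boundary $\{s=0\}$ is minimal. It is outer-minimizing, because the unit field $u^{-1}\partial_s$ has divergence $\sqrt y\ge0$. Hence $A=\sigma|\Sigma^L|$. Conditions (1)--(3) hold by construction, and $E<e_1|\Sigma^L|$.
\end{proof}

\end{document}
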